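\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Self-trapping of the two-dimensional polaron measure]
{A first-order self-trapping transition for the two-dimensional polaron measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar Brownian increments tilted by the Kac interaction
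$\alpha\eps\e^{-\eps|t-s|}V(\omega_t-\omega_s)$, with $V$ attractive and of short range. In two dimensions the Pekar variational problem predicts that self-trapping sets in continuously at a coupling $\alpha_c$ given by the sharp Gagliardo--Nirenberg inequality. We prove that as $\eps\to0$ the transition is in fact of first order, and that it occurs at $\alpha_c+(w_*+o(1))\sqrt{\eps\log(1/\eps)}$ with an explicit $w_*>0$. Below this point the effective mass has a finite limit, and the rescaled path converges to a universal polaron measure with contact interaction. Just above it the mass diverges and the rescaled path converges to the Pekar process of the Townes soliton. We also show that the renormalized Hamiltonian with contact coupling to optical phonons stays bounded below, as the cutoff is removed, if and only if $\alpha\le\alpha_c$. We construct the limit in this whole range. It has a ground state and a diffusive path measure even at $\alpha=\alpha_c$.
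\end{abstract}
\maketitle

\section{Introduction and summary}

Let $V=\varphi*\varphi$, where $\varphi\ge0$ is a radial Schwartz function on $\R^2$ with integral one, and let $\P$ be the law of planar Brownian increments. For a coupling $\alpha>0$ and a Kac parameter $\eps>0$, the polaron measure is
\begin{equation}\label{measure}
\d\widehat\P^{\alpha}_{\eps,T}=\frac1{Z(\alpha,\eps,T)}
\exp\Big\{\frac\alpha2\int_{-T}^T\int_{-T}^T\eps\e^{-\eps|t-s|}V(\omega_t-\omega_s)\,\d s\,\d t\Big\}\,\d\P .
\end{equation}
It describes an electron coupled to optical phonons of frequency $\eps$. As $T\to\infty$, the free energy $g(\alpha,\eps)=\lim\frac1{2T}\log Z(\alpha,\eps,T)$ and the limiting measure $\widehat\P^\alpha_\eps$ exist. The path obeys a central limit theorem with a variance $\sigma^2(\alpha,\eps)>0$, whose inverse is the \emph{effective mass} $m_{\rm eff}(\alpha,\eps)$; see \cite{M22,BP22,DS20}. By \cite{DV83}, $g(\alpha,\eps)$ converges as $\eps\to0$ to the Pekar value
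\begin{equation}\label{pekar}
g_0(\alpha)=\sup_{\|\psi\|=1}\cE(\psi),\qquad
\cE(\psi)=\alpha\la\psi^2,V*\psi^2\ra-\tfrac12\|\nabla\psi\|^2 ,
\end{equation}
where $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(\R^2)$. Mukherjee and Varadhan \cite{MV} proved the corresponding statement for paths. If \eqref{pekar} has a smooth positive maximizer $\psi$, unique up to shifts, then $\widehat\P^\alpha_\eps$ converges to the increments of the \emph{Pekar process}, the stationary diffusion with generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$. The electron is then caught in a well of its own making. The present article determines where and how this trapping begins.

\subsection{Self-trapping and the marginal dimension}
The strongly trapped polaron is by now well understood. For the Fr\"ohlich model, the quantum correction to the Pekar energy is known \cite{BS23}, and so are the order \cite{BMSV} and the Landau--Pekar constant \cite{B24} of the effective mass. Much less has been proved about an equally old question, the passage from a light polaron to a trapped one. At fixed $\eps$ nothing sharp happens, since the energy and the mass are analytic in $\alpha$ \cite{GL91}. (Localization is possible for slowly decaying memory kernels \cite{BSS25}.) A sharp transition must therefore be sought in the limit $\eps\to0$.

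The scaling argument of Emin and Holstein \cite{EH76} sorts short-range interactions by dimension. The Pekar functional binds at every coupling in one dimension, and it binds discontinuously in three. In two dimensions its two terms scale alike. Let $Q$ be the Townes soliton, the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ \cite{K89}, and put
\[
\psi_0=Q/\|Q\|,\qquad \rho_0=\psi_0^2,\qquad \alpha_c=\tfrac14\|Q\|^2\approx2.925 .
\]
The sharp Gagliardo--Nirenberg inequality \cite{W83} reads
\begin{equation}\label{GN}
\alpha_c\|\psi^2\|^2\le\tfrac12\|\nabla\psi\|^2\qquad(\|\psi\|=1),
\end{equation}
with equality for $\psi_0$ and all its dilates. So $g_0(\alpha)=0$ for $\alpha\le\alpha_c$. As $\alpha\downarrow\alpha_c$, one has $g_0(\alpha)\sim\kappa(\alpha-\alpha_c)^2$, and the optimal profile has the diverging radius $a(\alpha)^{-1/2}$ (Lemma \ref{lem:pekar}), where
\begin{equation}\label{constants}
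\kappa=\frac{\|\rho_0\|^4}{\alpha_c\,v\,\|\nabla\rho_0\|^2},\qquad
v=\int|x|^2V(x)\,\d x,\qquad a(\alpha)=\frac{2\kappa(\alpha-\alpha_c)}{\|\rho_0\|^2}.
\end{equation}
Pekar's theory thus predicts a continuous transition. (The lattice Holstein model, for which an abrupt crossover is seen numerically \cite{LBBM10,WBM26}, is different: there the static problem is already discontinuous \cite{KM93}.) However, at $\alpha_c$ the leading order does not distinguish between scales, and so the fluctuations neglected in \eqref{pekar} decide what happens.

\subsection{The contact polaron}
Write $(D_a\omega)_t=\sqrt a\,\omega_{t/a}$. Applying $D_\eps$ turns \eqref{measure} into a measure with Kac parameter one and potential $V_\eps=\varphi_\eps*\varphi_\eps$, where $\varphi_\eps=\eps^{-1}\varphi(\cdot/\sqrt\eps)$. In two dimensions, the Kac limit is therefore also the removal of an ultraviolet cutoff. Set
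\begin{equation}\label{action}
\begin{gathered}
S_T=\alpha\iint_{0<s<t<T}\e^{-(t-s)}V_\eps(\omega_t-\omega_s)\,\d s\,\d t-\alpha c_\eps T,\\
c_\eps=\int\frac{\widehat V(\sqrt\eps\,k)}{1+k^2/2}\frac{\d k}{(2\pi)^2}=\frac1{2\pi}\log_+\frac1\eps+O(1)\qquad(0<\eps<\infty).
\end{gathered}
\end{equation}
This is Varadhan's renormalization \cite{V69}: as $\eps\to0$, $S_T$ converges in $L^2(\P)$ to a weighted, renormalized self-intersection local time $S_T^*$. We write $S_{[s,t]}$ and $S^*_{[s,t]}$ for the same functionals on other intervals. The corresponding Hamiltonian at total momentum $p$ acts on the Fock space over $L^2(\R^2)$:
\[
\cH_\eps(p)=\tfrac12(p-P_{\rm f})^2+\mathcal N-\sqrt\alpha\,\big(\mathsf a(\varphi_\eps)+\mathsf a^*(\varphi_\eps)\big)+\alpha c_\eps .
\]
Here $\mathcal N$ is the number operator and $P_{\rm f}$ is the field momentum. The vacuum is denoted by $\Omega$.

The constructions of renormalized polaron Hamiltonians in \cite{LS19,L23} give operators that are bounded below at every coupling, and they do not cover this scale-critical model. For the unweighted self-intersection local time on a fixed time interval, exponential moments were studied in \cite{LG94,BrS95}, and Bass and Chen \cite{BC04} showed that their threshold is given by \eqref{GN}. Here we need bounds that are uniform in $T$ and that hold at the threshold itself. An endpoint problem of a similar kind was solved in \cite{OST22} for focusing Gibbs measures on the circle.

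\subsection{Main results}

\begin{theorem}[The contact polaron, including the critical coupling]\label{thm1}
If $\alpha>\alpha_c$, then $\inf\operatorname{spec}\cH_\eps(0)\to-\infty$ as $\eps\to0$. If $0<\alpha\le\alpha_c$, the following hold, with limits that do not depend on $\varphi$.
\begin{enumerate}
\item[(i)] For every $p$, $\cH_\eps(p)$ converges in the strong resolvent sense to a self-adjoint operator $\cH_*(p)$ that is bounded below. The bottom $-G(\alpha)$ of the spectrum of $\cH_*(0)$ is an eigenvalue, with an eigenvector not orthogonal to $\Omega$.
\item[(ii)] $\E\,\e^{S_T^*}<\infty$ for all $T$. The probability measures proportional to $\exp\{S^*_{[-n,n]}\}\,\d\P$ converge locally in total variation, as the integer $n$ tends to infinity, to a measure $\widehat\P_*^\alpha$ with stationary increments. Under $\widehat\P_*^\alpha$ the path obeys a central limit theorem with variance $\sigma_*^2(\alpha)>0$.
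\end{enumerate}
\end{theorem}

So without a cutoff there is a sharp transition at fixed phonon frequency, and it is discontinuous: the polaron is still mobile at $\alpha_c$, and it collapses at any larger coupling. The second theorem resolves this jump in the model \eqref{measure}. Define
\[
w_*=\sqrt{\frac{\alpha_c}{4\pi\kappa}} .
\]

\begin{theorem}[The first-order transition]\label{thm2}
Let $\eps\to0$ and $\alpha_\eps\to\alpha\in(0,\infty)$, and suppose that
\[
\frac{\alpha_\eps-\alpha_c}{\sqrt{\eps\log(1/\eps)}}\longrightarrow w\in[-\infty,\infty].
\]
\begin{enumerate}
\item[(i)] If $w<w_*$, then the law of $D_\eps\omega$ under $\widehat\P^{\alpha_\eps}_\eps$ converges locally in total variation to $\widehat\P_*^\alpha$, and
\[
m_{\rm eff}(\alpha_\eps,\eps)\to\sigma_*^{-2}(\alpha)<\infty,\qquad
\eps^{-1}g(\alpha_\eps,\eps)-\alpha_\eps c_\eps\to G(\alpha).
\]
\item[(ii)] If $w>w_*$, then $m_{\rm eff}(\alpha_\eps,\eps)\to\infty$. If in addition $\alpha=\alpha_c$, then the law of $D_{a(\alpha_\eps)}\omega$ under $\widehat\P^{\alpha_\eps}_\eps$ converges weakly to that of the increments of the stationary diffusion with generator $\frac12\Delta+\nabla\log Q\cdot\nabla$.
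\item[(iii)] If $w$ is finite, then
\[
\frac{g(\alpha_\eps,\eps)}{\eps\log(1/\eps)}\longrightarrow\frac{\alpha_c}{2\pi}+\kappa\,\big((w_+)^2-w_*^2\big)_+ .
\]
\end{enumerate}
\end{theorem}

The limit in (iii) has a corner at $w_*$. At this point the length scale of the polaron drops from $\eps^{-1/2}$ to order $(\eps\log(1/\eps))^{-1/4}$. For $0<w<w_*$ the Pekar problem binds, and yet the polaron is not trapped.

\begin{remark}
We do not determine the path measure at $w=w_*$, or the rate at which the mass diverges for $w>w_*$.
\end{remark}

\subsection{Outline of the proof}
We begin with a heuristic account, in the units of \eqref{action}. An electron confined to a radius $A^{-1/2}$ exchanges virtual phonons only at momenta above $\sqrt A$. It therefore loses the part $\frac\alpha{2\pi}\log A$ of its self-energy, and a Townes profile of this radius has free energy about
\[
(\alpha-\alpha_c)\|\rho_0\|^2A-\tfrac14\alpha v\|\nabla\rho_0\|^2\,\eps A^2-\frac{\alpha}{2\pi}\log A .
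\]
The logarithm breaks scale invariance and puts a barrier between $A\approx1$ and $A\approx a(\alpha)/\eps$, as in the Coleman--Weinberg mechanism \cite{CW73}. The two local maxima exchange their order at $w_*$.

A trial process gives the lower bound. The difficulty is the upper bound, which must detect $\log A$ beneath terms of size $A$, on all scales at once. We view the path and its exponentially weighted occupation measure, the \emph{cloud}, as a Markov process, and construct an explicit supersolution of its Feynman--Kac equation (Theorem \ref{thm:key}). The exponent of the supersolution is a norm of the cloud, damped above a frequency that the cloud itself selects. Without damping this would be a form of the completion of the square behind the upper bound in \cite{DV83}, and it would count the ultraviolet logarithm twice. The prefactor is a resolvent of a Schr\"odinger operator. The spectral gap of this operator follows from \eqref{GN} applied to two nodal domains, as in the Krahn--Szeg\H o inequality. No expansion around the soliton is needed.

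Below the transition the supersolution is a Lyapunov function, and it yields a renewal structure with exponential tails that are uniform in $\eps$. Above the transition it forces the cloud towards a single soliton, and the entropy argument of \cite{MV} identifies the process.

\smallskip
\noindent\emph{Organization of the article.} Section \ref{sec2} contains the analytic preliminaries, and Section \ref{sec3} the supersolution. Section \ref{sec4} derives the uniform estimates below the transition. The two theorems are proved in Section \ref{sec5}.

\section{Variational and resolvent estimates}\label{sec2}

\subsection{Notation}
Write $|u|_r=\|(1-\Delta)^{r/2}u\|$ for the norm of $H^r(\R^2)$, $P_{>N}$ for the Fourier projection onto $\{|k|>N\}$, and $R=(1-\frac12\Delta)^{-1}$. For $r>1$ we have $H^r\subset L^\infty$ and $L^1\subset H^{-r}$. We use the standard product estimate
\begin{equation}\label{product}
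|uu'|_{r''}\le C|u|_r|u'|_{r'}\qquad\text{if }r+r'>0,\quad r''\le\min(r,r'),\quad r''<r+r'-1 .
\end{equation}
Throughout, $\delta=\alpha-\alpha_c$.

\subsection{The Pekar problem near its threshold}

\begin{lemma}\label{lem:pekar}
We have $g_0(\alpha)=0$ for $\delta\le0$, $g_0(\alpha)>0$ for $\delta>0$, and $g_0(\alpha)\sim\kappa\delta^2$ as $\delta\downarrow0$. If $\|\psi_\delta\|=1$ and $\cE(\psi_\delta)\sim\kappa\delta^2$, then suitable translates of $a(\alpha)^{-1}\psi_\delta^2(\cdot/\sqrt{a(\alpha)})$ converge to $\rho_0$ in $L^2$.
\end{lemma}

\begin{proof}
Write $\psi=\sqrt a\,u(\sqrt a\,\cdot)$, with $a$ chosen so that $\|u^2\|=\|\rho_0\|$. Then
\[
a^{-1}\cE(\psi)=\delta\|\rho_0\|^2-\Big(\tfrac12\|\nabla u\|^2-\alpha_c\|u^2\|^2\Big)-\alpha\int\big(1-\widehat V(\sqrt a\,k)\big)|\widehat{u^2}(k)|^2\frac{\d k}{(2\pi)^2}.
\]
Both subtracted terms are nonnegative. Also $1-\widehat V(k)\asymp\min(1,k^2)$, and $1-\widehat V(k)\sim vk^2/4$ as $k\to0$. Taking $u=\psi_0$ and $a$ small gives the first two claims. Taking $a=a(\alpha)$ gives $\cE(\psi)\sim\kappa\delta^2$.

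Conversely, if $\cE(\psi)>0$, both subtracted terms are $O(\delta)$. As $\delta\downarrow0$, the functions $u$ then form an optimizing sequence for \eqref{GN}. By concentration-compactness and uniqueness \cite{W83,L84,K89}, $u^2\to\rho_0$ in $L^2$ up to translations. The last term now forces $a\to0$, and Fatou's lemma gives
\[
\cE(\psi)\le a\delta\|\rho_0\|^2-(1-o(1))\tfrac14\alpha_cv\|\nabla\rho_0\|^2a^2 .
\]
Without the $o(1)$, this quadratic has its maximum $\kappa\delta^2$ at $a=a(\alpha)$. The remaining claims follow.
\end{proof}

\subsection{Resolvents of rough, moving potentials}
For real $U\in H^2$ let $L=\frac12\Delta+U$, and let $\lambda\ge\lambda'\ge0$ be its two highest max-min values. If $\lambda>0$, it is a simple eigenvalue with a normalized eigenfunction $\psi>0$. Suppose that $|U|_{-1/4}\le b$. In this subsection, constants depend only on $b$. By \eqref{product}, $|u^2|_{1/4}\le C|u|_{3/4}^2$ and $|Uu|_{-1/4}\le C|u|_{5/4}$. Interpolation then gives
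\begin{gather}
|\la U,u^2\ra|\le\tfrac14\|\nabla u\|^2+C\|u\|^2,\label{form}\\
|u|_{2-r}\le C\big(|(z-L)u|_{-r}+\|u\|\big)\qquad\big(r\in\{\tfrac14,\tfrac12\},\ |z|\le C\big).\label{elliptic}
\end{gather}
In particular $\lambda\le C$ and $|\psi|_{7/4}+|\psi^2|_{7/4}\le C$. It also follows from \eqref{form} that, as forms on any subspace,
\begin{equation}\label{coercive}
z-L\ge\nu\ \text{ with }\ 0<\nu\le z\le C\quad\Longrightarrow\quad z-L\ge c\,\nu\,(1-\Delta).
\end{equation}

The next lemma isolates the part of the derivative of a resolvent that becomes singular when the potential changes by a point mass.

\begin{lemma}\label{lem:res}
Let $U$ and $q\ge0$ be locally Lipschitz functions of time with values in $H^2$. Let $z,\nu$ be locally Lipschitz real functions with $0<\nu\le z-\lambda$. Let
\[
f=\nu/z+\nu(z-L)^{-1}(U/z+q),\qquad\text{so that}\qquad(z-L)f=\nu(1+q).
\]
Suppose that at some time $|U|_{-1/4}+\|q\|\le b$, $b^{-1}\le z\le b$, and either
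\begin{enumerate}
\item[(a)] $z-\lambda\ge b^{-1}$, or
\item[(b)] $\lambda-\lambda'\ge b^{-1}$, and $\nu=z-\lambda$ at all nearby times.
\end{enumerate}
Then $c\nu\le f\le C$ at that time. If the data are differentiable there, then
\[
\|\dot f-fR\dot U-\nu R\dot q\|_{\infty}\le C\big(|\dot U|_{-9/8}+|\dot q|_{-9/8}+|\dot z|+|\dot\nu|\big).
\]
\end{lemma}

\begin{proof}
Put $h=U/z+q$ and $f_0=f-\nu/z$. By \eqref{coercive} and \eqref{elliptic}, $|f_0|_{7/4}\le C$, and so $f\le C$. Since $f\to\nu/z$ at infinity, its negative part has compact support. Testing the equation with this part and using $z>\lambda$ shows that $f\ge0$. The Feynman--Kac formula and Jensen's inequality now give
\[
f(x)\ge\nu\int_0^1\e^{-zt}\exp\Big\{\int_0^t\e^{s\Delta/2}U(x)\,\d s\Big\}\d t\ge c\nu,
\]
because $\|\e^{s\Delta/2}U\|_\infty\le Cs^{-5/8}$ for $s\le1$.

For the derivative, normalize the sum on the right of the claim to one. Let $y=R\dot U$ and $y'=R\dot q$, which are bounded in $H^{7/8}$. Differentiating the equation for $f$ gives
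\[
(z-L)(\dot f-fy-\nu y')=-\dot zf+(\dot\nu-\nu y)(1+q)+\nabla f\cdot\nabla y+fy-\nu(z-1-U)y'.
\]
Put $u=\dot f_0-fy-\nu y'\in H^2$. It differs from $\dot f-fy-\nu y'$ by the bounded constant $\frac{\d}{\d t}(\nu/z)$. The constant terms cancel in $(z-L)u$, and \eqref{product} gives $|(z-L)u|_{-1/2}\le C$. The two roughest terms are $\nabla f\cdot\nabla y\in H^{3/4}\cdot H^{-1/8}$ and $Uy'\in H^{-1/4}\cdot H^{7/8}$. By \eqref{elliptic} and $H^{3/2}\subset L^\infty$, it remains to bound $\|u\|$.

In case (a) this follows from \eqref{coercive}. In case (b), \eqref{coercive} bounds the part of $u$ orthogonal to $\psi$. Moreover $\la\psi,f_0\ra=\la\psi,h\ra$ at nearby times, and $\dot\psi=R_\perp(\dot U\psi)$, where $R_\perp$ is the reduced resolvent at $\lambda$. Hence
\[
\la\psi,\dot f_0\ra=\la\dot U,\psi R_\perp(h-f_0)\ra+\la\psi,\dot h\ra .
\]
Both $\psi$ and $R_\perp(h-f_0)$ are bounded in the algebra $H^{7/4}$, so the right side is bounded. Therefore $|\la\psi,u\ra|\le C$.
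\end{proof}

\section{The phonon cloud and a supersolution}\label{sec3}

From now on we use the units of \eqref{action}. Let $\widehat\P$ be the law of $D_\eps\omega$ under $\widehat\P_\eps^\alpha$, with $\omega_0=0$. Put
\[
Z_T=\E\,\e^{S_T},\qquad G_\eps=\lim_{T\to\infty}\frac{\log Z_T}T=\frac{g(\alpha,\eps)}\eps-\alpha c_\eps,\qquad
\Pi=\frac{g_0(\alpha)}\eps,\qquad \ell=\frac{\alpha_c}{4\pi}\log\frac1\eps .
\]
Let $\cE_\eps$ be the functional \eqref{pekar} with $V_\eps$ in place of $V$. Its supremum is $\Pi$. The letter $\tau$ denotes an exponential time of mean one, independent of the path.

\subsection{Known facts at fixed Kac parameter}
Let $H(\Q|\P)$ be the specific relative entropy of a law $\Q$ with stationary increments. By \cite[Proposition 5.2 and Section 5.2]{MV},
\begin{equation}\label{var}
G_\eps+\alpha c_\eps=\sup_\Q\big\{\alpha\,\E^\Q V_\eps(\omega_\tau)-H(\Q|\P)\big\},\qquad\text{and $\widehat\P$ is a maximizer.}
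\end{equation}
This formula, and the convergence of $g$ to $g_0$, hold for every continuous radial potential that vanishes at infinity \cite{DV83,MV}.

The Feynman--Kac formula reads $\E\,\e^{S_t+ip\cdot\omega_t}=\la\Omega,\e^{-t\cH_\eps(p)}\Omega\ra$. One has $\cH_\eps(p)\ge-G_\eps$, and $-G_\eps$ is a simple isolated eigenvalue of $\cH_\eps(0)$ whose normalized eigenvector $\Psi$ is not orthogonal to $\Omega$; see \cite[Section 2 and Lemma 3.1]{DS20}. Hence
\[
\widehat\E\,\e^{ip\cdot\omega_t}=\la\Psi,\e^{-t(\cH_\eps(p)+G_\eps)}\Psi\ra .
\]
Both formulas extend analytically in $p$, and $\operatorname{Re}\cH_\eps(ih)=\cH_\eps(0)-h^2/2$. This gives
\begin{equation}\label{subg}
\E\,\e^{S_t+h\cdot\omega_t}\le\e^{G_\eps t+h^2t/2},\qquad\widehat\E\,\e^{h\cdot\omega_t}\le\e^{h^2t/2}\qquad(h\in\R^2).
\end{equation}
Jensen's inequality for the spectral measure gives $\widehat\E\,\e^{ip\cdot\omega_{nt}}\ge(\widehat\E\,\e^{ip\cdot\omega_t})^n$. Taking $p$ of order $n^{-1/2}$ and letting $n\to\infty$, we get $2t\sigma^2\le\widehat\E|\omega_t|^2$. Thus $2\sigma^2\le\widehat\E|\omega_\tau|^2$. Since \eqref{subg} bounds the fourth moment of $\omega_\tau$,
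\begin{equation}\label{masscrit}
\omega_\tau\to0\ \text{ in $\widehat\P$-probability}\quad\Longrightarrow\quad m_{\rm eff}\to\infty .
\end{equation}
Finally, $V_\eps\ge0$ and $\E V_\eps(\omega_t)\le(2\pi t)^{-1}$. The latter gives $\E S_T\ge-\alpha/2\pi$. Therefore
\begin{equation}\label{super}
Z_{t+T}\ge Z_tZ_T,\qquad \e^{-\alpha/2\pi}\le Z_T\le\e^{G_\eps T}.
\end{equation}

\subsection{The cloud and its scale}
Let $\P_x$ be the law of Brownian motion started at $x$. Given a real $m\in L^2(\R^2)$, define
\[
m_t=\e^{-t}m+\int_0^t\e^{-(t-s)}\varphi_\eps(\cdot-\omega_s)\,\d s,\qquad
S_T^m=\alpha\int_0^T\big(\varphi_\eps*m_t(\omega_t)-c_\eps\big)\d t .
\]
The pair $(\omega_t,m_t)$ is a Markov process with $\dot m_t=\varphi_\eps(\cdot-\omega_t)-m_t$, and
\begin{equation}\label{linear}
S_T^m=S_T+\alpha\int_0^T\e^{-t}\varphi_\eps*m(\omega_t)\,\d t .
\end{equation}

For the rest of this section fix $\alpha_0>0$ and $\eta\in(0,\frac14]$, and assume that $\eps\le1$ and $\alpha_0\le\alpha\le\frac98\alpha_c$. Constants may depend on $\alpha_0,\eta,\varphi$, but not on $\eps$, $\alpha$ or $m$. We will choose a small absolute constant $\theta\le\frac18$, then a large $M$, and then a large $A_0\ge\max(M,4)$.

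Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$. For $A\ge1$ define Fourier multipliers and a norm by
\[
s_A(k)=\exp\big\{-\theta\chi\big(\log(k^2/A^{1+\eta})\big)\big\},\qquad s_A'=A\partial_As_A,\qquad\|m\|_A^2=\la m,s_Am\ra .
\]
Then $s_A(k)=1$ for $k^2\le A^{1+\eta}$, and
\begin{equation}\label{sprop}
(1+k^2/A)^{-1/4}\le s_A\le1,\qquad0\le s_A'\le2\theta s_A\mathbf 1_{\{k^2>A^{1+\eta}\}},\qquad|A\partial_As_A'|\le Cs_A .
\end{equation}
The ratio $(A_0+\|m\|_A^2)/A$ is strictly decreasing in $A$. We define the \emph{scale} $A=A(m)\ge A_0$ of the cloud as the unique solution of
\[
A=A_0+\|m\|_A^2 .
\]
It is a smooth, translation-invariant function of $m$. Its gradient is $2(1-\xi)^{-1}s_Am$, where $\xi=A^{-1}\la m,s_A'm\ra\in[0,2\theta]$. If $B=\max(A(m),A(m'))$, then $\|m+m'\|_{25B}^2\le5\|m+m'\|_B^2\le20B$, and so
\begin{equation}\label{doubling}
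A(m+m')\le25\max(A(m),A(m')).
\end{equation}
For $j\in\{0,1\}$ put
\[
\Sigma_j=\tfrac\alpha2A+j\alpha\sqrt A,\qquad\gamma=\frac{1+jA^{-1/2}}{1-\xi},\qquad
U=\alpha\,\varphi_\eps*(1+\gamma s_A)m,\qquad\Lambda=\alpha\gamma\|m\|_A^2 .
\]
We have $1\le\gamma\le2$, $\gamma-1\le2\xi+2A^{-1/2}$ and $\Lambda\ge\alpha(A-A_0)$. The gradient of $\Sigma_j$ is $\alpha\gamma s_Am$. Hence, when the process is at $(x,m)$,
\begin{equation}\label{HJ}
\alpha\,\varphi_\eps*m(x)+\dot\Sigma_j=U(x)-\Lambda .
\end{equation}
Let $L,\lambda,\lambda',\psi$ be associated with this $U$ as in Section \ref{sec2}.

We often pass to \emph{unit scale}. This means freezing the current value of $A$, substituting $x\mapsto x/\sqrt A$ in all functions, and dividing densities and energies (such as $m,U,\lambda,\Lambda$) by $A$. Time is not rescaled. Then $\varphi_\eps$ becomes $\varphi_{\eps A}$, and $s_A,s_A'$ become multipliers $s,s'$, with $s(k)=1$ for $|k|\le K:=A^{\eta/2}$. Writing $\|u\|_s^2=\la u,su\ra$, we have at unit scale
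\begin{equation}\label{unit}
|u|_{-1/4}\le\|u\|_s,\qquad\|m\|_s\le1,\qquad|U|_{-1/4}\le4\alpha_c .
\end{equation}

\subsection{The two highest levels in the field of the cloud}

\begin{lemma}\label{lem:levels}
If $\theta$ is small enough and $A_0$ is large enough, then for all $m$:
\begin{enumerate}
\item[(i)] $\lambda'\le\frac58\alpha A$.
\item[(ii)] If $\lambda>0$, then $\|\psi^2\|^2\le CA$ and
\[
\lambda-\Lambda\le\cE_\eps(\psi)-\tfrac\alpha4\|m-\varphi_\eps*\psi^2\|_A^2+C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work at unit scale. By \eqref{unit}, the estimates \eqref{form} and \eqref{elliptic} hold with absolute constants.

\smallskip\noindent\textbf{Step 1.} Suppose that $\lambda'>0$. A corresponding eigenfunction changes sign. Its normalized positive and negative parts $u_\pm$ satisfy $\lambda'=\la U,u_\pm^2\ra-\frac12\|\nabla u_\pm\|^2$, so they are bounded in $H^1$. Thus $\rho=\frac12(u_+^2+u_-^2)$ is bounded in $H^{1/2}$. Since $u_+u_-=0$, \eqref{GN} gives $\lambda'\le\la U,\rho\ra-2\alpha_c\|\rho\|^2$. Also
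\[
\la U,\rho\ra\le\alpha(1+\gamma)\|s^{-1/2}\rho\|\le\alpha(1+\gamma)\big(\|\rho\|+CK^{-1/4}\big).
\]
Maximizing over $\|\rho\|$ and using $\alpha\le\frac98\alpha_c$, we get $\lambda'\le\frac9{16}\alpha(\frac{1+\gamma}2)^2+C\alpha K^{-1/4}$. This proves (i).

\smallskip\noindent\textbf{Step 2.} Now let $\rho=\psi^2$, $\bar\rho=\varphi_{\eps A}*\rho$ and $d=m-\bar\rho$. We know that $|\rho|_{7/4}\le C$. We claim that
\begin{equation}\label{tail}
|P_{>K}\rho|_{1/4}\le C\big(K^{-3/2}\|d\|_s+A^{-1/2}\big).
\end{equation}
Let $t(N)=|P_{>N}\psi|_{7/4}$. A product of two functions with frequencies at most $N/2$ is annihilated by $P_{>N}$. Hence $|P_{>N}\rho|_{7/4}\le Ct(N/2)$. In the same way, the equation $(\lambda-\frac12\Delta)\psi=U\psi$ gives, for $N\ge1$,
\[
t(N)\le C\big(|P_{>N/2}U|_{-1/4}+|P_{>N/2}\psi|_{5/4}\big)\le C\|d\|_s+CN^{-1/2}t(N/4).
\]
In the last step we inserted $m=\bar\rho+d$ into $U$. After $n$ iterations, $t(N)\le C_n(\|d\|_s+N^{-n/2})$. Taking $n\ge2/\eta$ proves \eqref{tail}.

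\smallskip\noindent\textbf{Step 3.} Inserting $m=\bar\rho+d$ into $\lambda=\la U,\rho\ra-\frac12\|\nabla\psi\|^2$ and into $\Lambda$ gives the identity
\[
\lambda-\Lambda=\Big(\alpha\|\bar\rho\|^2-\tfrac12\|\nabla\psi\|^2\Big)-\alpha\gamma\|d\|_s^2+\alpha\la d,(1-\gamma s)\bar\rho\ra .
\]
By \eqref{sprop} and \eqref{unit}, $\xi\le2\theta\|P_{>K}m\|_s\le2\theta(\|d\|_s+\|P_{>K}\rho\|)$. So, with an absolute constant $C_0$,
\[
\|s^{-1/2}(1-\gamma s)\bar\rho\|\le|P_{>K}\rho|_{1/4}+(\gamma-1)\|\rho\|\le C_0\big(\theta\|d\|_s+|P_{>K}\rho|_{1/4}+A^{-1/2}\big).
\]
For small $\theta$ and large $A_0$, \eqref{tail} bounds this by $\frac12\|d\|_s+CA^{-1/2}$. The last two terms of the identity therefore sum to at most $-\frac\alpha4\|d\|_s^2+C/A$. Multiplying by $A$ gives (ii).
\end{proof}

Define $\cP_j(m)=\max(\lambda,\frac34\alpha A)-\Lambda$. If $\lambda\le\frac34\alpha A$, then $\cP_j\le\alpha A_0$. Otherwise Lemma \ref{lem:levels}(ii) applies, and $\cE_\eps(\psi)\le\delta\|\psi^2\|^2$ by \eqref{GN}. So once $A_0$ is fixed,
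\begin{equation}\label{Pbound}
\cP_j\le C+\min(\Pi,\,C\delta_+A).
\end{equation}

\subsection{The key estimate: a logarithmic cost for small clouds}

\begin{theorem}\label{thm:key}
For a suitable $A_0$ and $j\in\{0,1\}$, there is a function $F_j(x,m)$ with
\begin{equation}\label{Fbounds}
cA^{-1}\e^{\Sigma_j}\le F_j\le C\e^{\Sigma_j}
\end{equation}
and the following property. Under $\P_x$, the process $Y_t=\e^{S_t^m}F_j(\omega_t,m_t)$ is a martingale plus an absolutely continuous process with derivative at most $\cB_j(m_t)Y_t$, where
\begin{equation}\label{B}
\cB_j=\cP_j-(1-2\eta)\frac\alpha{2\pi}\log\min(A,\eps^{-1})+C .
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1.} Define
\begin{gather*}
z=\max(\lambda,\tfrac34\alpha A)+M,\qquad\nu=z-\max(\lambda,\tfrac{11}{16}\alpha A)\ge M,\\
q_0=A^{-1}\varphi_\eps*s_Am,\qquad q_1=A^{-1}\varphi_\eps*s_A'm,\qquad q=(1+q_0^2+q_1^2)^{1/2}-1 .
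\end{gather*}
Let $f$ solve $(z-L)f=\nu(1+q)$ as in Lemma \ref{lem:res}, and set $F_j=\e^{\Sigma_j}f$. Along the process, $U$ and $q$ are $C^1$ curves in $H^2$, and $z,\nu$ are locally Lipschitz. So $f$ is locally Lipschitz in time with values in $C_b^2(\R^2)$. For fixed $\eps$ and $m$, all these quantities have deterministic bounds on bounded time intervals. By It\^o's formula and \eqref{HJ}, the drift of $Y$ at the state $(x,m)$ is $Y$ times
\begin{equation}\label{drift}
z-\Lambda-\alpha c_\eps+\frac{\dot f(x)-\nu(1+q(x))}{f(x)} .
\end{equation}

Pass to unit scale, without dividing $f,q,q_0,q_1$ by $A$. Lemma \ref{lem:res} applies there with a constant $b$ that does not depend on $M$ or $A_0$, since $M\le A$ and $\|q\|\le2$. Indeed, case (a) holds if $\lambda\le\frac{11}{16}\alpha A$, and otherwise case (b) holds by Lemma \ref{lem:levels}(i). This proves \eqref{Fbounds}. Until $M$ and $A_0$ are chosen in Step 3, no constant depends on them.

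\smallskip\noindent\textbf{Step 2.} Put $\Gamma=1+q(x)$, which dominates $1$, $|q_0(x)|$ and $|q_1(x)|$. We have
\[
\frac{\dot A}A=\frac2{1-\xi}\Big(q_0(x)-\frac{\|m\|_A^2}A\Big),\qquad
\dot\xi=2q_1(x)-2\xi+O\Big(\frac{|\dot A|}A\Big).
\]
Hence $|\dot A|/A+|\dot\gamma|\le C\Gamma$. By \eqref{sprop} and \eqref{unit}, at unit scale
\begin{gather*}
\dot U=\alpha(1+\gamma s)V_{\eps A}(\cdot-x)+O_{H^{-1/4}}(\Gamma),\\
|\dot q|\le|\dot q_0|+|\dot q_1|\le|sV_{\eps A}|(\cdot-x)+|s'V_{\eps A}|(\cdot-x)+O_{L^2}(\Gamma).
\end{gather*}
The multipliers $s$ and $s'$ are fixed smooth symbols of order $-2\theta$, evaluated at $k/K$. Their kernels thus have $L^1$ norm at most $C$, and $L^p$ norm at most $CK^2=CA^\eta$ for some $p>1$. The same bounds hold for $sV_{\eps A}$ and $s'V_{\eps A}$. The kernel of $R$ is positive and lies in $L^{p'}$. It follows that
\[
|\dot U|_{-9/8}+|\dot q|_{-9/8}\le C\Gamma,\qquad\|R\dot q\|_\infty\le C(A^\eta+\Gamma).
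\]
Since $\dot\lambda=\la\dot U,\psi^2\ra$ when $\lambda>0$, we also get $|\dot z|+|\dot\nu|\le C\Gamma$ at unit scale, for almost every time. Finally,
\begin{align*}
R\dot U(x)&\le\alpha\int\frac{(1+2s(k))\widehat V(\sqrt{\eps A}\,k)}{1+k^2/2}\frac{\d k}{(2\pi)^2}+C\Gamma\\
&\le\alpha c_{\eps A}+2\alpha\min\Big(c_{\eps A},\frac\eta{2\pi}\log A\Big)+C\Gamma\\
&\le\alpha c_\eps-(1-2\eta)\frac\alpha{2\pi}\log\min(A,\eps^{-1})+C\Gamma,
\end{align*}
where the last line uses the asymptotics in \eqref{action}.

\smallskip\noindent\textbf{Step 3.} Insert these bounds into Lemma \ref{lem:res}. In the original scale, where $f\le C$ and $\nu/A\le C$, we obtain
\[
\dot f(x)\le f(x)\Big[\alpha c_\eps-(1-2\eta)\frac\alpha{2\pi}\log\min(A,\eps^{-1})\Big]+C_1\Gamma+C_1\nu A^{\eta-1}.
\]
Choose $M\ge2C_1$, and then $A_0\ge M$ so large that Lemma \ref{lem:levels} holds and $A_0^{1-\eta}\ge2C_1$. The last two terms then sum to at most $\nu\Gamma$, which is subtracted in \eqref{drift}. As $z-\Lambda=\cP_j+M$, the theorem follows.
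\end{proof}

\section{Uniform estimates below the transition}\label{sec4}

In this section we are in the situation of Theorem \ref{thm2}(i), $\eps$ is small, and we write $\alpha$ for $\alpha_\eps$. By Lemma \ref{lem:pekar}, $\Pi/\ell\to(w_+/w_*)^2<1$. Fix $\eta$ with $w_+/w_*<1-2\eta$. If $A\le\eps^{\eta-1/2}$, then $\delta_+A\le1$. For larger $A$ we have $\frac{\alpha_c}{2\pi}\log\min(A,\eps^{-1})\ge(1-2\eta)\ell$. Since $\Pi=0$ unless $\alpha>\alpha_c$, \eqref{Pbound} and \eqref{B} give $\cB_j\le C-c\log\min(A,\eps^{-1})$ in both cases. So there is a constant $A_1$ such that, for all small $\eps$,
\begin{equation}\label{lyap}
\cB_j\le-1+C\,\mathbf 1_{\{A\le A_1\}} .
\end{equation}
We will also use the following consequences of \eqref{Fbounds}:
\begin{equation}\label{Fratio}
F_j\ge c,\qquad F_0\le CA\,\e^{-\alpha\sqrt A}F_1 .
\end{equation}
Only clouds $m\ge0$ occur below.

\subsection{A Harnack inequality}
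Let $Z_T(x,m)=\E_x\e^{S_T^m}$.

\begin{lemma}\label{lem:harnack}
Uniformly in $\eps,x,m$ and $T$,
\begin{gather}
Z_T\le Z_T(x,m)\le CF_0(x,m)Z_T,\label{H1}\\
\E_x\big[\e^{S_T^m}F_1(\omega_T,m_T)\big]\le\e^{-T}F_1(x,m)+CF_0(x,m)Z_T,\label{H2}\\
c\,\e^{G_\eps T}\le Z_T\le\e^{G_\eps T},\qquad0\le G_\eps\le C.\label{H3}
\end{gather}
\end{lemma}

\begin{proof}
The lower bound in \eqref{H1} follows from \eqref{linear}. Let $\mathcal K$ be the supremum of $Z_T(x,m)/(F_0(x,m)Z_T)$ over $x,m,T$. It is finite for each $\eps$, by \eqref{linear}, \eqref{Fbounds} and the bound $\|\varphi_\eps*m\|_\infty\le C_\eps\sqrt A$. If $A(m)\le A_1$, the Cauchy--Schwarz inequality, \eqref{linear} and \eqref{doubling} give
\[
Z_T(x,m)\le Z_T^{1/2}Z_T(x,2m)^{1/2}\le C\mathcal K^{1/2}Z_T .
\]
For general $m$, let $\zeta$ be the first time at which $A(m_t)\le A_1$. Theorem \ref{thm:key} and \eqref{lyap} give $\E_x\exp\{S^m_{\zeta\wedge T}\}\le CF_0(x,m)$. By \eqref{super}, $Z_t\le CZ_T$ for $0\le t\le T$. The strong Markov property at $\zeta\wedge T$ now yields $Z_T(x,m)\le C(1+\mathcal K^{1/2})F_0(x,m)Z_T$. Thus $\mathcal K\le C(1+\mathcal K^{1/2})$, which proves \eqref{H1}.

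By \eqref{lyap}, the drift of $Y_t=\e^{S_t^m}F_1(\omega_t,m_t)$ is at most $-Y_t+C\e^{S_t^m}$. Integrating this and using \eqref{H1} gives \eqref{H2}. The Markov property at time $t$, together with \eqref{H1}, \eqref{Fratio} and \eqref{H2}, gives $Z_{t+T}\le CZ_tZ_T$. Hence $CZ_T\ge\e^{G_\eps T}$. Finally $\cB_0\le C$ gives $G_\eps\le C$, and the rest of \eqref{H3} follows from \eqref{super}.
\end{proof}

\subsection{Removal of the cutoff on a finite interval}

\begin{lemma}\label{lem:UI}
For fixed $T$, $S_T$ converges in $L^2(\P)$ to a limit $S_T^*$ that does not depend on $\varphi$, and $\e^{S_T}\to\e^{S_T^*}$ in $L^1(\P)$. Moreover $S_T^*\to0$ in $L^2(\P)$ as $T\to0$.
\end{lemma}

\begin{proof}
We use a Tanaka formula, as in \cite{R86}. Let $u_t=\int_0^t\e^{-(t-s)}RV_\eps(\cdot-\omega_s)\,\d s$. Since $RV_\eps(0)=c_\eps$, It\^o's formula gives
\[
S_T=\alpha\int_0^T\nabla u_t(\omega_t)\cdot\d\omega_t-\alpha u_T(\omega_T).
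\]
The functions $RV_\eps$ converge to the kernel of $R$ in $W^{1,3/2}$. Also, for $t\le T$,
\[
\E\Big(\int_0^t|h(\omega_t-\omega_s)|\,\d s\Big)^2\le CT^{2/3}\|h\|_{L^{3/2}}^2 ,
\]
because the heat kernel at time $s$ has $L^3$ norm $Cs^{-2/3}$. This proves both statements about $L^2$. The argument applies to any smooth approximate identity in place of $V_\eps$.

It remains to show that $\e^{S_T}$ is uniformly integrable. Start from $m=0$, and let $\zeta$ be the first time at which $A(m_t)=N$, where $N>A_0$. By \eqref{H1}, \eqref{Fratio} and Theorem \ref{thm:key},
\[
\E[\e^{S_T};\zeta\le T]\le C_TN\e^{-\alpha\sqrt N}\,\E[\e^{S_\zeta}F_1(\omega_\zeta,m_\zeta);\zeta\le T]\le C_TN\e^{-\alpha\sqrt N}.
\]
Before time $\zeta$ we have $|m_t|_{-1/4}^2\le N$. Apply Lemma \ref{lem:res}(a) with $U=2\alpha\varphi_\eps*m_t$, $q=0$, $\nu=1$ and a large constant $z=z(N)$. It gives $c_N\le f\le C_N$ and $\dot f(\omega_t)\le2\alpha c_\eps f(\omega_t)+C_N$. Up to time $\zeta$, the drift of $\e^{2S_t}f(\omega_t)$ is therefore at most $C_N$ times this process. So $\E[\e^{2S_T};\zeta>T]\le C_{N,T}$. The two bounds together give uniform integrability.
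\end{proof}

\subsection{Renewal times}
We use the representation by random intervals from \cite{MV18,BP22}. Sample a path on $[0,n]$ from $\e^{S_n^m}\d\P_x/Z_n(x,m)$. Given the path, sample a Poisson process of intervals $(s,t)\subset[0,n]$ with intensity $\alpha\e^{-(t-s)}V_\eps(\omega_t-\omega_s)\,\d s\,\d t$, and of intervals $(-\infty,t)$, $0<t<n$, with intensity $\alpha\e^{-t}\varphi_\eps*m(\omega_t)\,\d t$. Call the joint law $\mathbf P^n_{x,m}$. An integer is \emph{covered} if it lies in one of the intervals.

These laws have a Markov property. Condition on the path up to an integer time $i$ and on the intervals that end by time $i$. Replace all left endpoints below $i$ by $-\infty$, and shift time by $i$. Then the rest of the configuration has law $\mathbf P^{n-i}_{\omega_i,m_i}$.

\begin{lemma}\label{lem:tails}
Uniformly in $\eps$, $\ \mathbf P^n_{0,0}(1,\dots,n-1\text{ are all covered})\le C\e^{-cn}$.
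\end{lemma}

\begin{proof}
We make repeated attempts at regeneration, in the manner of \cite{SZ99}.

\smallskip\noindent\textbf{Step 1.} By \eqref{H2} and \eqref{Fratio}, there is $A_2\ge A_0$ such that $\E_x[\e^{S_1^m}F_1(\omega_1,m_1)]\le\frac12F_1(x,m)$ whenever $A(m)>A_2$. From now on let $A(m)\le A_2$, and write $\mathbf P=\mathbf P^n_{x,m}$. For $r\le n$, Lemma \ref{lem:harnack} and \eqref{Fratio} show that the path on $[0,r]$ has density at most $C\e^{S_r^m}F_0(\omega_r,m_r)/Z_r$ under $\mathbf P$, and that $\mathbf E\,A(m_r)\le C$. For integers $r$ with $2r\le n$, iterating the contraction above gives
\begin{equation}\label{return}
\mathbf P\big(A(m_i)>A_2\text{ for }i=r,\dots,2r\big)\le C2^{-r}Z_r/Z_{2r}\le C2^{-r}.
\end{equation}

\smallskip\noindent\textbf{Step 2.} Let $D$ be the first right endpoint of an interval $(-\infty,t)$, with $D=\infty$ if there is none. Then $\mathbf P(D=\infty)=Z_n/Z_n(x,m)\ge c$. Put $X_r=\alpha\int_r^n\e^{-t}\varphi_\eps*m(\omega_t)\,\d t$. Given the path up to time $r$, the expectation of $\exp\{\e^rX_r\}$ is
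\[
\frac{Z_{n-r}(\omega_r,m_r+m)}{Z_{n-r}(\omega_r,m_r)}\le CF_0(\omega_r,m_r+m)\le\e^{CA(m_r)},
\]
by \eqref{H1} and \eqref{doubling}. Jensen's inequality and Step 1 give
\begin{equation}\label{detect}
\mathbf P(r<D<\infty)\le\mathbf EX_r\le C\e^{-r}.
\end{equation}

\smallskip\noindent\textbf{Step 3.} On $\{D<\infty\}$ let $\Theta\ge1$ be the first integer $i\in[D,n]$ with $A(m_i)\le A_2$, or $\Theta=n$ if there is none. By \eqref{return} and \eqref{detect}, $\mathbf P(D<\infty,\Theta>2r)\le C2^{-r}$. Since $\mathbf P(D<\infty)\le1-c$, there is a uniform $\beta>0$ with $\mathbf E[\e^{\beta\Theta};D<\infty]\le1$.

Let $\pi_n$ be the supremum, over $(x,m)$ with $A(m)\le A_2$, of the $\mathbf P^n_{x,m}$-probability that $0,\dots,n-1$ are all covered, and let $\pi_0=1$. The Markov property gives $\pi_n\le\sup\mathbf E[\pi_{n-\Theta};D<\infty]$. By induction, $\pi_n\le\e^{-\beta n}$. Finally, under $\mathbf P^n_{0,0}$, apply the Markov property at the first $i\ge1$ with $A(m_i)\le A_2$. By \eqref{return} this time has an exponential tail, and the lemma follows.
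\end{proof}

\section{The two phases: proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec5}

\subsection{Proof of Theorem \ref{thm2}(i) and Theorem \ref{thm1}(ii)}
A constant coupling $\alpha\le\alpha_c$ satisfies the assumptions of Section \ref{sec4}, so both statements can be proved together. By \eqref{H3}, $|G_\eps-T^{-1}\log Z_T|\le C/T$. With Lemma \ref{lem:UI}, this shows that $G_\eps$ has a limit $G(\alpha)$, and that
\begin{equation}\label{limitZ}
c\,\e^{G(\alpha)T}\le\E\,\e^{S_T^*}\le\e^{G(\alpha)T}.
\end{equation}

Let $I_n$ be $\e^{S_n}$ times the conditional probability, given the path and with $m=0$, that $1,\dots,n-1$ are all covered. Splitting at the first uncovered positive integer gives
\begin{equation}\label{renewal}
\e^{S_n}=\sum_{i=1}^nI_i\,\e^{S_{[i,n]}} .
\end{equation}
Define a measure on path pieces of integer length $n$ by $\varpi_\eps(n,\d\omega)=\e^{-G_\eps n}I_n\,\P(\d\omega)$, and let $p_n$ be the mass of the pieces of length $n$. By \eqref{renewal}, $\e^{-G_\eps n}Z_n$ is the renewal sequence of $(p_n)$. It lies in $[c,1]$, so $\sum p_n=1$. Also $p_1\ge c$, and $p_n\le C\e^{-cn}$ by Lemma \ref{lem:tails}.

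Iterating \eqref{renewal} shows that the path measure on $[-n,n]$ is a concatenation of independent $\varpi_\eps$-pieces, conditioned on one of them ending at time $n$. By the renewal theorem, $\widehat\P$ is the concatenation of such pieces along the stationary renewal process on $\mathbb Z$.

Lemma \ref{lem:UI}, \eqref{renewal} and the independence of increments show by induction that each $I_n$ converges in $L^1(\P)$. Hence $\varpi_\eps$ converges in total variation to a probability measure $\varpi_*$ with the same tail bound, and the length-biased laws converge as well. The previous paragraph applies equally to $S^*$ and $\varpi_*$. This constructs $\widehat\P_*^\alpha$ and shows that $\widehat\P\to\widehat\P_*^\alpha$ locally in total variation. The limit inherits stationarity of the increments.

By \eqref{subg}, $\e^{-G_\eps n}\E[I_n|\omega_n|^4]\le Cn^2$. So the pieces of length $n$ contribute at most $Cn\sqrt{p_n}$ to the second moment of the displacement of a piece, and these second moments converge as $\eps\to0$. The displacement has a rotation-invariant law. The central limit theorem for renewal sums therefore holds under both $\widehat\P$ and $\widehat\P_*^\alpha$, and
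\[
\sigma^2(\alpha_\eps,\eps)=\frac{\int|\omega_n|^2\,\d\varpi_\eps}{2\int n\,\d\varpi_\eps}\longrightarrow\frac{\int|\omega_n|^2\,\d\varpi_*}{2\int n\,\d\varpi_*}=\sigma_*^2(\alpha).
\]
The limit is positive because the pieces of length one have positive mass and a density with respect to $\P$.\qed

\subsection{Proof of the rest of Theorem \ref{thm1}}
If $\alpha>\alpha_c$, then $\eps G_\eps\to g_0(\alpha)>0$, which gives the first assertion. Now let $\alpha\le\alpha_c$. The exponential vectors $e(u)$ of real Schwartz functions are total in Fock space. For them, the Feynman--Kac formula reads $\la e(u),\e^{-T\cH_\eps(p)}e(u')\ra=\E\,\e^{S_T+\Xi}$, with
\[
\Xi=ip\cdot\omega_T+\e^{-T}\la u,u'(\cdot-\omega_T)\ra+\sqrt\alpha\int_0^T\big[\e^{-t}\varphi_\eps*u(\omega_t)+\e^{t-T}\varphi_\eps*u'(\omega_t-\omega_T)\big]\d t .
\]
The factor $\e^\Xi$ is bounded, and it converges uniformly as $\eps\to0$.

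The inner product $\la\e^{-T\cH_\eps(p)}e(u),\e^{-T\cH_{\eps'}(p)}e(u)\ra$ is given by the same formula on $[0,2T]$, with cutoff $\eps$ on the first half and $\eps'$ on the second. Call the resulting action $S'$. In it the two halves interact through the approximate identity $\varphi_\eps*\varphi_{\eps'}$, so the proof of Lemma \ref{lem:UI} shows that $S'\to S_{2T}^*$ in $L^2(\P)$ as $\eps,\eps'\to0$. The Cauchy--Schwarz inequality in Fock space, with $u=0$ and $p=0$, gives $\limsup\E\,\e^{S'}\le\E\,\e^{S_{2T}^*}$. By Scheff\'e's lemma, $\e^{S'}\to\e^{S_{2T}^*}$ in $L^1(\P)$. Hence the vectors $\e^{-T\cH_\eps(p)}e(u)$ form a Cauchy family.

As $\|\e^{-T\cH_\eps(p)}\|\le\e^{G_\eps T}$, the semigroups converge strongly to a self-adjoint semigroup of norm at most $\e^{G(\alpha)T}$, which does not depend on $\varphi$. It is weakly continuous at $T=0$, because $\e^{S_T^*}\to1$ in $L^1(\P)$ by Lemma \ref{lem:UI} and \eqref{limitZ}. So it equals $\e^{-T\cH_*(p)}$ for a self-adjoint $\cH_*(p)\ge-G(\alpha)$, and strong resolvent convergence follows. By \eqref{limitZ}, the spectral measure of $\cH_*(0)$ in the state $\Omega$ has an atom at $-G(\alpha)$.\qed

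\subsection{Proof of Theorem \ref{thm2}(ii) and (iii)}
In Steps 1--3 we assume that $\alpha_\eps\to\alpha_c$ and $w>w_*$, and we again write $\alpha$ for $\alpha_\eps$. Then
\[
\Pi\sim\kappa\delta^2/\eps,\qquad\Pi/\ell\to(w/w_*)^2\in(1,\infty],\qquad A_*:=a(\alpha)/\eps\asymp\delta/\eps\asymp\sqrt{\Pi/\eps}.
\]

\smallskip\noindent\textbf{Step 1: a lower bound.} Let $\rho=A_*\rho_0(\sqrt{A_*}\,\cdot)$. In \eqref{var}, take the increments of the stationary diffusion with generator $\mathcal L=\frac12\Delta+\nabla\log\sqrt\rho\cdot\nabla$. Their entropy is $\frac12\|\nabla\sqrt\rho\|^2$. In $L^2(\rho)$, the centered part $u$ of $\e^{ik\cdot x}$ has squared norm $1-|\widehat\rho(k)|^2$, and $\la u,(1-\mathcal L)u\ra_\rho\le1+k^2/2$. By the Cauchy--Schwarz inequality,
\[
\E^\Q\e^{ik\cdot\omega_\tau}=|\widehat\rho|^2+\la u,(1-\mathcal L)^{-1}u\ra_\rho\ge|\widehat\rho|^2+\frac{(1-|\widehat\rho|^2)^2}{1+k^2/2}\ge|\widehat\rho|^2+\frac{1-2|\widehat\rho|^2}{A_*+k^2/2}.
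\]
Integrating against $(2\pi)^{-2}\widehat V_\eps(k)\,\d k$, we find
\begin{equation}\label{lower}
G_\eps\ge\cE_\eps(\sqrt\rho)+\alpha(c_{\eps A_*}-c_\eps)-C=\Pi-\ell-o(\Pi).
\end{equation}

\smallskip\noindent\textbf{Step 2: the shape of the cloud.} Let $\mu=\int_0^\infty\e^{-s}\delta_{\omega_{-s}}\d s$ and $\bar m=\varphi_\eps*\mu$. Fix a small $\eta$. Theorem \ref{thm:key}, started from $m=0$, gives $\E\exp\{S_T-\int_0^T\cB_0(m_t)\,\d t\}\le C$. By the entropy inequality,
\[
\widehat\E\Big[S_T-\int_0^T\cB_0(m_t)\,\d t\Big]\le TH(\widehat\P|\P)+C .
\]
For fixed $\eps$, the function $\cB_0$ is translation invariant, continuous, and bounded on bounded sets. Dividing by $T$, letting $T\to\infty$ and using \eqref{var}, we obtain
\begin{equation}\label{upper}
G_\eps\le\widehat\E\,\cB_0(\bar m).
\end{equation}
If $A<\eps^{-1/2}$, then $\cB_0\le C+C\delta\eps^{-1/2}=O(\sqrt\Pi)$ by \eqref{Pbound}. If $A\ge\eps^{-1/2}$, then
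\[
\cB_0\le\cP_0-(1-2\eta)\ell+C\le\Pi-(1-2\eta)\ell+C'=:B^* .
\]
Here $B^*\ge c_0\Pi$ for small $\eps$, with $c_0>0$ independent of $\eta$. So $\cB_0\le B^*$ everywhere. As $\eta$ is arbitrary, \eqref{lower} and \eqref{upper} give
\begin{equation}\label{Gtrapped}
G_\eps=\Pi-\ell+o(\Pi).
\end{equation}

They also give $\widehat\E[B^*-\cB_0(\bar m)]\le3\eta\Pi$ for small $\eps$. Hence $B^*-\cB_0(\bar m)\le\sqrt\eta\,\Pi$ with probability at least $1-3\sqrt\eta$. Suppose that $\sqrt\eta<c_0/2$. On this event we must have $A\ge\eps^{-1/2}$ and $\cP_0\ge(1-\sqrt\eta)\Pi-C$. Then $\lambda>\frac34\alpha A$, and Lemma \ref{lem:levels}(ii) and \eqref{Pbound} show that
\[
\cE_\eps(\psi)\ge(1-2\sqrt\eta)\Pi,\qquad\|\varphi_\eps*(\mu-\psi^2)\|_A^2\le C\Pi,\qquad A\ge c\Pi/\delta\ge cA_* .
\]
Push all measures forward by $x\mapsto\sqrt{A_*}\,x$. By \eqref{sprop}, the squared $H^{-1/4}$ norm of the image of $\varphi_\eps*(\mu-\psi^2)$ is at most $C\Pi/A_*\le C\delta\to0$. The mollifier becomes $\varphi_{a(\alpha)}$, and $a(\alpha)\to0$. Now apply Lemma \ref{lem:pekar} to $\psi$, and recall that $\eta$ is arbitrary. We conclude that there is a random vector $y$, measurable with respect to the path, such that
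\begin{equation}\label{shape}
\text{the image of $\mu$ under $x\mapsto\sqrt{A_*}\,x-y$ converges weakly to $\rho_0(x)\,\d x$ in probability.}
\end{equation}
The distance between two independent copies of $\tau$ has the law of $\tau$. So $\omega_\tau$ has the law of the difference of two independent samples from $\mu$. By \eqref{shape}, it tends to zero in probability, and \eqref{masscrit} gives $m_{\rm eff}\to\infty$.

\smallskip\noindent\textbf{Step 3: the path.} Let $J=\widehat\E V_\eps(\omega_\tau)$ and fix $\vartheta>0$. Use $\widehat\P$ as a trial law in \eqref{var} at the coupling $\alpha+\vartheta\delta$, and apply \eqref{Gtrapped} at both couplings. This gives
\[
\vartheta\delta\,(J-c_\eps)\le\big((1+\vartheta)^2-1+o(1)\big)\kappa\delta^2/\eps .
\]
Since $c_\eps=o(A_*)$ and $\vartheta$ is arbitrary, $J\le(1+o(1))A_*\|\rho_0\|^2$. By \eqref{var} and the case of equality in \eqref{GN},
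\begin{equation}\label{entropy}
\limsup A_*^{-1}H(\widehat\P|\P)\le\limsup A_*^{-1}\alpha J\le\tfrac12\|\nabla\psi_0\|^2 .
\end{equation}

Consider the process $X_t=\sqrt{A_*}\,\omega_{t/A_*-\tau}-y$. Its increments have the law of those of $D_{A_*}\omega$, whose specific entropy is $H(\widehat\P|\P)/A_*$. By \eqref{shape}, $X_0$ converges in law to $\rho_0(x)\,\d x$. A time shift by $t$ changes the law of $X$ by at most $|t|/A_*$ in total variation, because $\tau$ is independent of $(\omega,y)$. The specific entropy is lower semicontinuous and has compact level sets \cite[Lemma 4.1]{MV}. So the laws of $X$ are tight, and every limit point is a stationary process with marginal $\rho_0$ whose increments have entropy at most $\frac12\|\nabla\psi_0\|^2$.

We now use \cite[Lemmas 4.2 and 4.5]{MV}, whose proofs do not depend on the dimension. They apply because $\log\psi_0$ has bounded first and second derivatives. They state that the entropy of the increments of such a process is $\frac12\|\nabla\psi_0\|^2$ plus its specific entropy relative to the diffusion with generator $\frac12\Delta+\nabla\log\psi_0\cdot\nabla$. The second term must vanish, so the limit is this diffusion in its stationary state. Since $D_{A_*}D_\eps=D_{a(\alpha)}$, this proves (ii) when $\alpha_\eps\to\alpha_c$.

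\smallskip\noindent\textbf{Step 4: larger couplings.} Suppose that $\alpha_\eps\to\alpha>\alpha_c$. Let $W_n(x)=\e^{-|x|^2/n^2}$, and let $g_n$ be the Pekar value of the potential $\alpha V-W_n/n$. Use $\widehat\P$ as a trial law for this potential in \eqref{var}, and let $\eps\to0$. If $\psi_n$ attains $g_n$ up to $n^{-2}$, we get
\[
\liminf_{\eps\to0}\widehat\E\,W_n(\omega_\tau/\sqrt\eps)\ge n\big(g_0(\alpha)-g_n\big)\ge\la\psi_n^2,W_n*\psi_n^2\ra-\frac1n .
\]
The sequence $(\psi_n)$ is maximizing for $g_0(\alpha)>0$, so it is relatively compact in $L^2$ up to translations \cite[Section III]{L84}. The right side therefore tends to one as $n\to\infty$. Thus $\omega_\tau/\sqrt\eps$ is tight, and \eqref{masscrit} completes the proof of (ii).

\smallskip\noindent\textbf{Step 5: the free energy.} Recall that $g=\eps(G_\eps+\alpha_\eps c_\eps)$ and $\ell=\kappa w_*^2\log(1/\eps)$. Statement (iii) follows from \eqref{H3} if $w<w_*$, and from \eqref{Gtrapped} if $w>w_*$. The case $w=w_*$ follows from these two, because $g$ is increasing in the coupling.\qed

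\end{document}
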